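\documentclass[12pt]{amsart}

\usepackage{amssymb, hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\cI{{\mathcal I}}
\newcommand\cO{{\mathcal O}}
\newcommand\cV{{\mathcal V}}
\newcommand\fm{\mathfrak{m}}
\newcommand\tX{{\widetilde X}}
\renewcommand\div{{\rm div}}
\newcommand\ord{{\rm ord}}
\newcommand\red{{\rm red}}
\newcommand\SL{{\rm SL}}
\newcommand\Spec{{\rm Spec}}

\numberwithin{equation}{section}

\title[Equivariant resolutions in complexity at most one]
{Varieties of complexity at most one have equivariant resolutions
in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Let a connected reductive group act on a variety over an algebraically
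closed field of any characteristic. Assume that a Borel subgroup has an
orbit of codimension at most one. We show that the variety has an
equivariant resolution of singularities. In particular, every homogeneous
space of complexity at most one has a smooth projective equivariant
compactification, whether or not its stabilizer is reduced.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:int}

Let $G$ be a connected reductive group over an algebraically closed field
$k$, and $X$ a $G$-variety. The \emph{complexity} of $X$ is the smallest
codimension of an orbit of a Borel subgroup $B$; it equals the
transcendence degree of $k(X)^B$. The normal varieties of complexity zero
are the spherical varieties. In characteristic zero, every $G$-variety has
an equivariant resolution of singularities (see
\cite[Prop.~3.9.1]{Kollar}). In positive characteristic, resolutions exist
up to dimension three by \cite{CP}. Beyond this, it is an open question
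whether even homogeneous spaces have smooth equivariant compactifications
(see \cite[\S 5.2]{Brion}). We solve the equivariant resolution problem in
complexity at most one, for all dimensions and characteristics:

\begin{theorem}\label{thm:res}
Let $X$ be a $G$-variety of complexity at most $1$, and $Z \subsetneq X$ a
closed $G$-stable subscheme. Then there are a smooth quasi-projective
$G$-variety $\tX$ and a projective birational equivariant morphism
$\pi : \tX \to X$ such that $\pi^{-1}(Z)$ is a divisor with simple normal
crossings support.
\end{theorem}

For tori, the result goes back to \cite{KKMS}. For general $G$ in
characteristic zero, explicit resolutions are obtained from the local
structure theorem, which reduces the problem to a torus action on a slice;
see \cite{BLV,BP} for spherical varieties, and \cite[\S 16]{Timashev} for
complexity one. In positive characteristic, that theorem only holds up to
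finite morphisms (see \cite[\S 1]{Knop93}). These may be inseparable or
wildly ramified, so that the slice no longer describes the singularities.

\begin{corollary}\label{cor:comp}
Let $H \subset G$ be a closed subgroup scheme such that $G/H$ has
complexity at most $1$. Then $G/H$ has a smooth projective equivariant
compactification whose boundary is a divisor with simple normal crossings.
Every equivariant compactification of $G/H$ is dominated by one of these.
\end{corollary}

Smooth compactifications in positive characteristic were constructed by
Strickland for adjoint semisimple groups \cite{Strickland}, by De Concini
and Springer for adjoint symmetric spaces in characteristic $\neq 2$
\cite{DS}, and by Tange for further spherical homogeneous spaces
\cite{Tange}. The complexity of $G/H$ only depends on $(H_{\red})^0$. Thus
Corollary \ref{cor:comp} allows all infinitesimal thickenings and finite
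extensions of a given stabilizer. Non-spherical examples include
$\SL_2/H$ for any finite subgroup scheme $H$, and $\SL_3/H$ whenever
$(H_{\red})^0$ is a maximal torus. We do not settle the question for
homogeneous spaces of higher complexity.

In place of the local structure theorem, we use the following result,
which holds in any complexity. Recall that a valuation $v$ of $k(X)/k$
satisfies
\[ \dim_{\bQ} (v(k(X)^*) \otimes \bQ) + {\rm trdeg}_k \, k(v)
\leq \dim(X), \]
where $k(v)$ is the residue field. It is called \emph{Abhyankar} if
equality holds.

\begin{theorem}\label{thm:loc}
Let $G$ be any connected linear algebraic group, $X$ a normal projective
$G$-variety, $v$ a $G$-invariant Abhyankar valuation of $k(X)$, and
$E \subset k(X)^*$ a finite set. Then there are a normal projective
$G$-variety $X'$ and a birational equivariant morphism $X' \to X$ with the
following properties at the center $\xi'$ of $v$.
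\begin{enumerate}
\item[{\rm (i)}] The ring $\cO_{X',\xi'}$ is regular, and has regular
parameters $x_1,\ldots,x_d$ which are local equations of $G$-stable prime
divisors.
\item[{\rm (ii)}] Each element of $E$ is the product of a unit and a
Laurent monomial in $x_1,\ldots,x_d$.
\end{enumerate}
\end{theorem}

For the trivial group, this is the local uniformization theorem of Knaf
and Kuhlmann \cite{KK}. We deduce Theorem \ref{thm:loc} from their result
in Section \ref{sec:loc}, by showing that a suitable toric blow-up of any
uniformization is $G$-stable.

Theorem \ref{thm:res} and Corollary \ref{cor:comp} are proved in Section
\ref{sec:res}. In complexity at most one, all invariant valuations turn
out to be Abhyankar. Moreover, on high enough models, equivariant
modifications are locally monomial blow-ups. This allows us to patch the
local uniformizations by Zariski's compactness argument \cite{Zariski}.
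Our handling of invariant valuations, $B$-eigensections and colors follows
the Luna--Vust theory of embeddings \cite{LV,Knop91}.

\medskip

\noindent
{\bf Notation and conventions.}
Varieties are integral and separated. The group $G$ is smooth, and
$g \in G$ means $g \in G(k)$. Since $G$ is connected, it stabilizes each
irreducible component of a closed $G$-stable subset.

We fix the field $F := k(X)$ with its action of $G$. A \emph{model} is a
normal projective $G$-variety with function field $F$. A model $X'$ lies
\emph{above} $X$ if the birational map $X' \dashrightarrow X$ is a
morphism. Finitely many models have a \emph{join}, which lies above each
of them: the normalization of the closure of the diagonal generic point in
their product. Every model has an ample $G$-linearized line bundle
\cite{Sumihiro}. A scheme-theoretic point of a model is \emph{stable} if
its closure is $G$-stable.

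Valuations are trivial on $k$ and may have any rank; we identify them with
their rings $\cO_v$. A valuation is \emph{invariant} if
$g \cO_v = \cO_v$ for all $g \in G$.

\section{Proof of Theorem \ref{thm:loc}}
\label{sec:loc}

In this section, $G$ is a connected linear algebraic group and $X$ is a
model. We first collect some constructions of models.

Let $L$ be a linearized line bundle on $X$, and $W \subset H^0(X,L)$ a
non-zero submodule. The normalized graph $X_W$ of
$X \dashrightarrow \bP(W^*)$ is a model. It is the normalized blow-up of
the fractional ideal generated by $W/s$, for any non-zero $s \in W$.

Likewise, let $\cI \subset F$ be a non-zero coherent fractional ideal on
$X$ such that $g \cI = \cI$ for all $g \in G$. Then its normalized blow-up
is a model. Indeed, $\cI = \cO_X$ on a dense open $G$-stable subset
$\Omega$. Choose a linearized $L$ such that $\cI \otimes L$ is globally
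generated. Its global sections form a finite-dimensional submodule of the
rational $G$-module $H^0(\Omega,L)$, and the blow-up is the graph of the
associated equivariant rational map.

\begin{lemma}\label{lem:val}
\begin{enumerate}
\item[{\rm (i)}] The stable points of $X$ are exactly the centers of the
invariant valuations.
\item[{\rm (ii)}] If $v$ is invariant and $s$ is a non-zero section of a
linearized line bundle $L$, then $v(gs/s) = 0$ for all $g \in G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The center of an invariant valuation is unique, hence stable. The
generic point of $X$ is the center of the trivial valuation. If $\xi$ is
another stable point, then the normalized blow-up of its closure contains
a $G$-stable prime divisor which dominates this closure. The order along
that divisor is an invariant valuation with center $\xi$.

(ii) The subspaces $V_s := \{ t \in H^0(X,L) \mid t/s \in \cO_v \}$, where
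$s \neq 0$, are totally ordered by inclusion. Since $V_{gs} = g V_s$ has
the same dimension as $V_s$, these two subspaces are equal.
\end{proof}

We say that $f \in F^*$ is \emph{adapted} to $X$ if the following holds at
every stable point $\xi$: one of $f$, $f^{-1}$ lies in $\cO_{X,\xi}$, and
$gf/f$ is a unit of $\cO_{X,\xi}$ for all $g \in G$.

Such an $f$ is also adapted to all models above $X$. The components of
$\div(f)$ through $\xi$ are permuted by $G$, and hence are $G$-stable. If
$v$ has center $\xi$ and $v(f) \geq 0$, then $f \in \cO_{X,\xi}$; it is a
unit if $v(f) = 0$.

\begin{lemma}\label{lem:adapted}
Any finite subset of $F^*$ is adapted to some model above $X$.
\end{lemma}

\begin{proof}
It is enough to treat one function $f = s/t$, where $s,t$ are sections of
a linearized line bundle. Let $W_1$, $W_2$ be the submodules generated by
$s$, $t$, and let $W_3 := W_1 + W_2$. Let $X'$ be the join of the three
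models $X_{W_i}$. Consider a stable point $\xi$ of $X'$, and an invariant
valuation $v$ with center $\xi$.

The $\cO_{X',\xi}$-module generated by $W_i/s$ is free of rank one. As
$\cO_v$ dominates $\cO_{X',\xi}$, any element of minimal value generates
this module. By Lemma \ref{lem:val}, all the $gs$ have minimal value in
$W_1$, and so the $gs/s$ are units. The same holds for the $gt/t$.
Finally, $s$ or $t$ has minimal value in $W_3$, and so $f^{-1}$ or $f$ is
regular at $\xi$.
\end{proof}

We also need a standard property of monomial valuations.

\begin{lemma}\label{lem:monomial}
Let $R$ be a regular local ring, essentially of finite type over $k$, with
fraction field $F$. Let $v$ be a valuation dominating $R$, and assume that
$R$ has regular parameters $y_1,\ldots,y_d$ with rationally independent
values. Let $E \subset F^*$ be finite. Then the group of Laurent monomials
in the $y_j$ has a basis $x_1,\ldots,x_d$, consisting of elements of
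positive value, such that:
\begin{enumerate}
\item[{\rm (i)}] The localization $R'$ of $R[x_1,\ldots,x_d]$ at the
center of $v$ is regular, with regular parameters $x_1,\ldots,x_d$.
\item[{\rm (ii)}] Each element of $E$ is the product of a unit of $R'$ and
a Laurent monomial. Moreover, $E \cap \cO_v \subset R'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every non-zero $b \in R$ is a finite sum $\sum_m u_m y^m$ with distinct
exponents $m$ and units $u_m$. To see this, expand $b$ in the completion
of $R$ over a coefficient field, and take the minimal exponents $m$ which
occur. By faithful flatness, $b$ lies in the ideal of $R$ generated by
these $y^m$. The coefficients are units by the minimality of the $m$.

The $y^m$ have distinct values. Call the one of smallest value, $y^{m_0}$,
the leading monomial of $b$. Write each $f \in E$ as a quotient of two
elements of $R$. Let $M$ be the finite set consisting of the $y_j$, the
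monomials $y^{m-m_0}$ arising from these numerators and denominators, and
the quotient of the two leading monomials for each $f \in E \cap \cO_v$.
Then $M \subset \cO_v$.

Choose a proper toric resolution of $\Spec \, k[M]$. The restriction of
$v$ to $k(y_1,\ldots,y_d)$ has its center in a chart
$\Spec \, k[x_1,\ldots,x_d]$, where the $x_i$ form a basis of the Laurent
monomials. The $v(x_i)$ are non-negative and rationally independent, hence
positive. Each element of $M$ is a monomial in the $x_i$ with non-negative
exponents. This gives (ii).

The ideal $(x_1,\ldots,x_d)$ of $R[x_1,\ldots,x_d]$ contains the $y_j$,
and is contained in the center of $v$. Hence it is maximal, equals this
center, and has the same residue field as $R$. So
$\dim(R') = \dim(R) = d$, which gives (i).
\end{proof}

We now prove Theorem \ref{thm:loc}.

\medskip \noindent
{\bf Step 1.} There is a ring $R$ as in Lemma \ref{lem:monomial} for the
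given valuation $v$.

\begin{proof}
Let $d$ be the rational rank of $v$. We use \cite[Thm.~1.1]{KK}: if $v$ is
Abhyankar and $k(v)/k$ is separable, then $v$ is centered at a smooth
point of codimension $d$ on some variety with function field $F$.
Moreover, finitely many prescribed non-zero elements of $\cO_v$ can be
made monomials in one system of regular parameters, up to units.

Here separability holds because $k$ is perfect. Prescribe $d$ elements
with rationally independent values. Then the values of the $d$ parameters
$y_j$ are rationally independent as well.
\end{proof}

\medskip \noindent
{\bf Step 2.} There are a model $X_1$ above $X$ to which the $y_j$ are
adapted, and a ring $R'$ as in Lemma \ref{lem:monomial}, such that
\[ R \subset S \subset R', \]
where $S$ is the local ring of $X_1$ at the center $\xi_1$ of $v$.

\begin{proof}
Write $R$ as a localization of $k[a_1,\ldots,a_N]$ with all $a_i \neq 0$.
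By Lemma \ref{lem:adapted}, we may choose $X_1$ so that the $a_i$ and the
$y_j$ are adapted. Then $S$ contains the $a_i$. As $\cO_v$ dominates both
$R$ and $S$, it follows that $R \subset S$.

Next, write $S$ as a localization of $k[b_1,\ldots,b_{N'}]$ with all
$b_i \neq 0$. Apply Lemma \ref{lem:monomial} to
$E \cup \{ b_1,\ldots,b_{N'} \}$. The resulting ring $R'$ contains the
$b_i$, and hence contains $S$.
\end{proof}

\medskip \noindent
{\bf Step 3.} The ring $R'$ is the local ring of a model $X'$ as in
Theorem \ref{thm:loc}.

\begin{proof}
By Step 2, $R'$ is the localization of $S[x_1,\ldots,x_d]$ at the center
of $v$. Choose a monomial $u \in S$ in the $y_j$ such that all the $u x_i$
lie in $S$, and put
\[ I := \prod_{i=1}^d (u, u x_i) \subset S. \]
Since the $g y_j/y_j$ are units of $S$, we have $gI = I$ for all
$g \in G$. So the largest coherent ideal $\cI \subset \cO_{X_1}$ with
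stalk $I$ at $\xi_1$ satisfies $g\cI = \cI$. Its normalized blow-up $X'$
is therefore a model.

The local ring of $X'$ at the center of $v$ is the corresponding
localization of the normalization of $S[x_1,\ldots,x_d]$. As $R'$ is
normal, this ring is $R'$. Finally, the $g x_i/x_i$ are units of $R'$, and
so the prime divisor defined by $x_i$ is $G$-stable.
\end{proof}

\section{Proofs of Theorem \ref{thm:res} and Corollary \ref{cor:comp}}
\label{sec:res}

From now on, $G$ is reductive and the complexity is at most $1$. We
construct a toroidal model in several steps, and then resolve it.

\medskip \noindent
{\bf Step 1.} We may assume that $X$ is a model and $Z$ is an effective
Cartier divisor.

\begin{proof}
By the equivariant Chow lemma \cite[Thm.~2]{Sumihiro} and normalization,
we may take $X$ normal and quasi-projective. It is then a $G$-stable open
subset of a normal projective $G$-variety, by \cite[Thm.~1]{Sumihiro}.
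Replace $X$ with this variety and $Z$ with its schematic closure, and then
take the normalized blow-up of $Z$. A resolution of the resulting pair
restricts to a resolution of the original one.
\end{proof}

An \emph{eigenfunction} or \emph{eigensection} is a non-zero element of
$F$, or a non-zero section of a linearized line bundle, on which $B$ acts
by a character. The components of its divisor are $B$-stable. A
\emph{color} is a prime divisor which is stable under $B$ but not under
$G$. A stable point is \emph{uncolored} if it lies on no color.

\begin{lemma}\label{lem:eigen}
Let $\xi$ be a stable point of a model, and $L$ an ample linearized line
bundle.
\begin{enumerate}
\item[{\rm (i)}] Let $Y \subsetneq \overline{\{\xi\}}$ be closed and
$G$-stable, possibly empty. Then some eigensection of a positive power of
$L$ vanishes on $Y$ but not at $\xi$.
\item[{\rm (ii)}] Every proper irreducible closed $B$-stable subset
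through $\xi$ lies in the zero locus of an eigenfunction which is regular
at $\xi$.
\item[{\rm (iii)}] If $\xi$ is uncolored, then every such subset lies in a
$G$-stable prime divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We use the following consequence of geometric reductivity: a regular
$B$-eigenfunction on a closed $G$-stable subvariety of an affine
$G$-variety has a power which extends to a regular $B$-eigenfunction on
the whole variety (see \cite[Thm.~1.1]{Knop91} or
\cite[App.~D]{Timashev}).

For large $n$, the sections of $L^{\otimes n}$ that vanish on $Y$ restrict
to a non-zero $G$-module of sections on $\overline{\{\xi\}}$. This module
contains a $B$-eigenvector. Extend a power of it to the spectrum of the
section ring of $L$, and take the homogeneous component of the appropriate
degree.

(ii) By the Lie--Kolchin theorem, some eigensection of a power of $L$
vanishes on the given subset. By (i), another one does not vanish at
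$\xi$. Take the quotient of suitable powers of these two sections.

(iii) This follows from (ii).
\end{proof}

The next lemma is the reason why local uniformizations can be patched.

\begin{lemma}\label{lem:blowup}
Let $X'$ be a model above a model $X$. There are eigenfunctions
$h_0,\ldots,h_m$ such that, over a neighborhood of each uncolored stable
point of $X$, the model $X'$ is the normalized blow-up of the fractional
ideal $(h_0,\ldots,h_m)$.
\end{lemma}

\begin{proof}
Let $L'$ be an ample linearized line bundle on $X'$. By Lemma
\ref{lem:eigen} (i) and noetherian induction, there are eigensections
$s_0,\ldots,s_m$ of a common power of $L'$ whose common zero locus
contains no non-empty closed $G$-stable subset. The submodule $W$ that
they generate has no base point, and so defines a finite morphism
$X' \to \bP(W^*)$. Thus $X'$ is the normalized graph of
$X \dashrightarrow \bP(W^*)$. In other words, it is the normalized blow-up
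of the fractional ideal generated by all the $g s_j/s_0$.

Put $h_j := s_j/s_0$. It suffices to check that $g s_j/s_j$ is a unit at
each uncolored stable point $\xi \in X$. Let $D$ be a prime divisor
through $\xi$, with strict transform $D'$ on $X'$. Then
\[ \ord_D(g s_j/s_j) = \ord_{g^{-1}D'}(s_j) - \ord_{D'}(s_j). \]
If one of the terms on the right is non-zero, then $D$ or $g^{-1}D$ is
$B$-stable. Both pass through $\xi$, so $D$ is $G$-stable and the two
terms are equal. The order is thus zero in all cases, and we conclude by
the normality of $X$.
\end{proof}

\medskip \noindent
{\bf Step 2.} Let $K := F^B$. Denote by $C$ the smooth projective curve
with function field $K$, or $\Spec(k)$ if $K = k$, and by $\eta$ its
generic point.

If $C$ is a curve, we replace $X$ with a higher model to which some
non-constant $t \in K$ is adapted, and $Z$ with its pull-back. The local
ring at any stable point then contains the integral closure in $K$ of
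$k[t]$ or of $k[t^{-1}]$. So the rational map to $C$ is defined at every
stable point, both on $X$ and on all models above it. Only such models are
considered below.

We say that a stable point is \emph{over} $y \in C$ if it maps to $y$. A
prime divisor is over $y$ if its generic point maps to $y$. Note that a
prime divisor through a stable point over $y$ is over $y$ or over $\eta$.
Also, if $y$ is closed, then a stable specialization of a point mapping to
$y$ is again over $y$.

The group of eigenfunctions modulo $K^*$ embeds into the character group
of $B$. Choose eigenfunctions $f_1,\ldots,f_r$ which generate this
quotient. Put $E_{\eta} := \{ f_1,\ldots,f_r \}$. For $y \neq \eta$, put
$E_y := E_{\eta} \cup \{ t_y \}$, where $t_y \in K$ is a uniformizer at
$y$. Then, for any $y \in C$,
\begin{equation}\label{eqn:gen}
\text{the group of eigenfunctions is generated by } \cO_{C,y}^*
\text{ and } E_y.
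\end{equation}
Together with Lemma \ref{lem:eigen} (ii), this shows that every $B$-stable
prime divisor through a stable point over $y$ occurs in the divisor of an
element of $E_y$. We record two consequences:
\begin{enumerate}
\item[(a)] A model has only finitely many $G$-stable prime divisors over
$y$.
\item[(b)] If $E_y$ is adapted to a model, then all its stable points over
$y$ are uncolored.
\end{enumerate}

Let $\cV_y$ be the set of invariant valuations $v$ such that
$\cO_v \cap K = \cO_{C,y}$. Every invariant valuation lies in exactly one
$\cV_y$, and its centers are over $y$.

\medskip \noindent
{\bf Step 3.} Every invariant valuation $v$ is Abhyankar.

\begin{proof}
Let $v \in \cV_y$, and let $M \subset F^*$ be the subgroup generated by
$E_y$. Choose $z_1,\ldots,z_e \in M$ whose values form a basis of $v(M)$.
Then $e$ is at most the rational rank of $v$. Take a model to which $E_y$
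and a finite generating set of $\ker(v \vert_M)$ are adapted, and let
$\xi$ be the center of $v$. By (b), $\xi$ is uncolored. By
(\ref{eqn:gen}), every eigenfunction is the product of a unit at $\xi$ and
a Laurent monomial in the $z_i$.

Let $Y$ be the closure of $\xi$, and $L$ an ample linearized line bundle.
Consider all eigensections of positive powers of $L$ that vanish on $Y$.
Their common zero locus $V$ is cut out by finitely many of them, say
$s_1,\ldots,s_N$. We claim that $Y$ is an irreducible component of $V$.

Indeed, let $Y'$ be a component of $V$ containing $Y$. For each $i$,
choose a component $D_i$ of $\div(s_i)$ containing $Y'$. Each $D_i$ is
$G$-stable, since $\xi$ is uncolored. As $Y'$ is a component of
$\bigcap_i D_i$, it is $G$-stable too. If $Y' \neq Y$, then Lemma
\ref{lem:eigen} (i) gives an eigensection that vanishes on $Y$ but not on
$Y'$. This contradicts $Y' \subset V$, and proves the claim.

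Divide powers of the $s_i$ by powers of an eigensection which does not
vanish at $\xi$. After discarding units, we obtain Laurent monomials
$\mu_1,\ldots,\mu_N$ in the $z_i$ which generate an $\fm_{\xi}$-primary
ideal of the local ring $\cO_{\xi}$. So the fiber of
\[ \Spec(\cO_{\xi}) \longrightarrow \Spec \, k[\mu_1,\ldots,\mu_N] \]
through $\xi$ has dimension zero. The target has dimension at most $e$,
and hence $\dim(\cO_{\xi}) \leq e$. It follows that
\[ {\rm trdeg}_k \, k(v) \geq \dim(Y) \geq \dim(X) - e. \]
Thus $v$ is Abhyankar.
\end{proof}

\medskip \noindent
{\bf Step 4.} Let $\Delta$ be a closed subset of a normal variety $Y$. We
say that $(Y,\Delta)$ is \emph{toroidal} at a point if some Zariski
neighborhood of this point has a smooth morphism to a normal toric
variety, under which $\Delta$ is the preimage of the toric boundary. This
is an open condition. It holds if $Y$ is smooth and $\Delta$ has simple
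normal crossings.

A fractional ideal is \emph{monomial} if it is locally a finite sum of
sheaves $\cO_Y(-D)$, where the $D$ are Weil divisors supported on
$\Delta$. Toric prime divisors are normal, so their smooth pull-backs are
reduced and locally irreducible. Hence, on a small enough chart, a
monomial fractional ideal is the pull-back of a torus-stable one. Blowing
up and normalization commute with smooth base change. Therefore the
normalized blow-up of a monomial fractional ideal on a toroidal pair is
toroidal, for the preimage of $\Delta$.

For an uncolored stable point $\xi$ of a model, denote by $\Delta(\xi)$
the union of the $G$-stable prime divisors through $\xi$. There are
finitely many of these, by Step 2.

\begin{lemma}\label{lem:fiber}
For each $y \in C$, there is a model $X_y$ to which $E_y$ is adapted, with
the following property. If $X'$ is any model above $X_y$, and
$\xi' \in X'$ is a stable point over $y$, then $(X',\Delta(\xi'))$ is
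toroidal at $\xi'$.
\end{lemma}

\begin{proof}
Start with a model to which $E_y$ is adapted, and let $v \in \cV_y$. By
Step 3, Theorem \ref{thm:loc} applies to this model, $v$ and $E_y$. It
gives a model $X_v$, and a union $\Delta_v$ of $G$-stable prime divisors
defined by regular parameters at the center of $v$.

Let $\Omega_v$ be the locus where $X_v$ is smooth and $\Delta_v$ has
simple normal crossings, minus the $G$-stable prime divisors that occur in
the divisor of an element of $E_y$ but not in $\Delta_v$. This is an open
subset. It contains the center of $v$, by Theorem \ref{thm:loc} (ii).

Consider a model $X'$ above $X_v$, and a stable point $\xi' \in X'$ over
$y$ whose image $\xi$ lies in $\Omega_v$. Then $\xi$ is uncolored. By
(\ref{eqn:gen}), the divisor of any eigenfunction is supported on
$\Delta_v$ near $\xi$. So Lemma \ref{lem:blowup} shows that $X'$ is the
normalized blow-up of a monomial fractional ideal over a neighborhood of
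$\xi$. Hence $(X',\Delta')$ is toroidal at $\xi'$, where $\Delta'$ is the
preimage of $\Delta_v$.

The components of $\Delta'$ through $\xi'$ are $G$-stable divisors.
Conversely, each $G$-stable prime divisor through $\xi'$ occurs in the
divisor of an eigenfunction, by Lemma \ref{lem:eigen} (ii), and so lies in
$\Delta'$. Thus $\Delta' = \Delta(\xi')$ near $\xi'$.

It remains to reduce to finitely many $v$. Identify a valuation ring with
its characteristic function on $F$. Then $\cV_y$ is closed in the compact
space $\{0,1\}^F$, as each of its defining conditions involves finitely
many elements of $F$. Having a center in a given affine open subset of a
model means containing finitely many given functions, which is an open
condition. So the sets
\[ \{ w \in \cV_y \mid \text{the center of } w \text{ on } X_v
\text{ lies in } \Omega_v \} \]
form an open cover of $\cV_y$. Choose a finite subcover, and let $X_y$ be
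the join of the corresponding models $X_v$. By Lemma \ref{lem:val} (i),
every $\xi'$ as in the statement maps into one of the chosen $\Omega_v$.
\end{proof}

\medskip \noindent
{\bf Step 5.} There are a model $Y$ above $X$ and a closed $G$-stable
subset $\Delta \subset Y$ containing the preimage of $Z$, such that
$(Y,\Delta)$ is toroidal everywhere.

\begin{proof}
The non-toroidal locus of a $G$-stable pair is closed and $G$-stable, so
its generic points are stable. It therefore suffices to check the toroidal
property at stable points.

Let $X_1$ be the model given by Lemma \ref{lem:fiber} for $y = \eta$, and
let $\Delta_1$ be the union of its $G$-stable prime divisors over $\eta$.
Then $(X_1,\Delta_1)$ is toroidal at all stable points over $\eta$. If
$K = k$, this proves the assertion. Assume now that $C$ is a curve.

Choose a finite set $\Sigma$ of closed points of $C$ satisfying two
conditions. First, the generic points of the non-toroidal locus of
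$(X_1,\Delta_1)$ are over $\Sigma$. Second, each component of the
pull-back of $Z$ is over $\Sigma \cup \{\eta\}$. Then $(X_1,\Delta_1)$ is
toroidal at every stable point which is not over $\Sigma$.

\smallskip

We first remove the colors over $\Sigma$. Let $D$ be a color through a
stable point over $y \in \Sigma$. Since $E_{\eta}$ is adapted to $X_1$,
Step 2 shows that $D$ occurs in $\div(t_y)$. So there are finitely many
such $D$, and each is over the corresponding point $y$.

For each of them, take the normalized blow-up of the coherent ideal
$\sum_{g \in G} \cO_{X_1}(-gD)$. This is a model. It is isomorphic to
$X_1$ outside $\bigcap_g gD$, all of whose stable points are over $y$.
Locally on this model, the pull-back of the ideal is generated by a single
local section of some $\cO_{X_1}(-gD)$. That section is invertible away
from the preimage of $\bigcap_g gD$, and vanishes on the strict transform
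of $gD$. Hence this strict transform misses the neighborhood in question.
So the strict transforms of the $gD$ have no common point. In particular,
the strict transform of $D$ contains no stable point.

Let $X_2$ be the join of $X_1$ and these models. The exceptional divisors
of $X_2 \to X_1$ are $G$-stable, so every color of $X_2$ is the strict
transform of a color of $X_1$. Thus all stable points of $X_2$ over
$\Sigma$ are uncolored.

Let $\Delta_2$ be the union of the $G$-stable prime divisors of $X_2$ over
$\Sigma \cup \{\eta\}$. It contains the preimage of $Z$. Near a stable
point which is not over $\Sigma$, the pair $(X_2,\Delta_2)$ is isomorphic
to $(X_1,\Delta_1)$, and hence is toroidal.

\smallskip

Next, let $X_3$ be the join of $X_2$ and the models $X_y$ for
$y \in \Sigma$. It has the desired local form over $\Sigma$, but possibly
not elsewhere. We correct this as follows. Let $h_0,\ldots,h_m$ be given
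by Lemma \ref{lem:blowup} for $X_3 \to X_2$, and let $D_j$ be the part of
$\div(h_j)$ supported on $\Delta_2$. Define $Y \to X_2$ as the normalized
blow-up of the $G$-stable fractional ideal
\[ \cI := \sum_{j=0}^m \cO_{X_2}(-D_j), \]
and let $\Delta$ be the preimage of $\Delta_2$. Consider a stable point
$\xi \in Y$, with image $\xi_2 \in X_2$.

If $\xi$ is not over $\Sigma$, then $(X_2,\Delta_2)$ is toroidal at
$\xi_2$, and $\cI$ is monomial. So $(Y,\Delta)$ is toroidal at $\xi$, by
Step 4.

If $\xi$ is over $y \in \Sigma$, then $\xi_2$ is uncolored. Hence
$D_j = \div(h_j)$ near $\xi_2$, and $Y$ coincides with $X_3$ over a
neighborhood of $\xi_2$. By (b) and Lemma \ref{lem:fiber}, $\xi$ is
uncolored and $(Y,\Delta(\xi))$ is toroidal at $\xi$. Lemma
\ref{lem:eigen} (iii) at $\xi_2$ shows that each component of
$\Delta(\xi)$ maps into $\Delta_2$. The same lemma at $\xi$ shows that
each component of $\Delta$ through $\xi$ lies in $\Delta(\xi)$. So
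$\Delta = \Delta(\xi)$ near $\xi$, and $(Y,\Delta)$ is toroidal there.
\end{proof}

\medskip \noindent
{\bf Step 6.} We finish the proof of Theorem \ref{thm:res}. By Step 5,
$Y \setminus \Delta \subset Y$ is a toroidal embedding without
self-intersection in the sense of \cite{KKMS}. By
\cite[Ch.~II, \S 2, Thm.~11*]{KKMS}, which holds in any characteristic,
there is a monomial ideal $\cI \subset \cO_Y$ whose normalized blow-up
$\tX$ is a smooth toroidal embedding without self-intersection. In
particular, the preimage of $\Delta$ has simple normal crossings.

We check that $g\cI = \cI$ for all $g \in G$. Both ideals are monomial.
They have the same stalk at each stable point, because the components of
$\Delta$ are $G$-stable. In a toric chart, the locus where they differ is
the preimage of a closed torus-stable subset. So each component of this
locus is a component of an intersection of components of $\Delta$, and has
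a stable generic point. The locus is therefore empty.

Thus $\tX$ is a model. The pull-back of $Z$ is a Cartier divisor supported
in the preimage of $\Delta$, and so $\tX \to X$ has the required
properties. \qed

\medskip \noindent
{\bf Proof of Corollary \ref{cor:comp}.}
The smooth quasi-projective $G$-variety $G/H$ has an equivariant
compactification, by \cite{Sumihiro}. Let $X$ be any one, and apply
Theorem \ref{thm:res} with $Z$ the reduced boundary. Then $\tX$ is
complete and quasi-projective, hence projective. The largest open subset
of $X$ over which $\pi$ is an isomorphism is non-empty and $G$-stable, and
so contains $G/H$. The complement of $G/H$ in $\tX$ is the support of
$\pi^{-1}(Z)$. \qed

\begin{remark}\label{rem:limits}
The morphism $\pi$ of Theorem \ref{thm:res} is an isomorphism over a dense
open $G$-stable subset. We do not claim that this subset can be taken to
be the whole smooth locus.

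The bound on the complexity is needed for Step 3: a surface with trivial
action already has invariant valuations which are not Abhyankar. Trivial
actions also show that the analogue of Theorem \ref{thm:res} in complexity
$c$ contains resolution of singularities for all varieties of dimension
$c$.
\end{remark}

\end{document}
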